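\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\gs}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\GF{{\rm GF}}
\def\PG{{\rm PG}}

\begin{document}

\title{On explicit designs in finite projective and polar spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a $v$--dimensional vector space over $\GF(q)$. A $t$--$(v,k,\lambda)_q$ design is a set of $k$--subspaces of $V$ covering every $t$--subspace exactly $\lambda$ times. Non--trivial designs are known to exist for all $t$ by probabilistic arguments, but explicit examples were known only for $t \le 3$. By gluing cosets of rank distance codes along a fixed subspace, we construct a non--trivial $t$--$(v,k,\lambda)_q$ design for every $q$, every $t$ and all $v,k$ with $3t \le k \le v-3t$, and also for every $k>2t$ if $v$ is large. This solves a problem of Fazeli, Lovett and Vardy. It also shows that the least dimension admitting a non--trivial $t$--design is linear in $t$. By using symmetric, Hermitian and alternating matrices, we obtain non--trivial $t$--designs of $k$--subspaces in every finite classical polar space of rank $n$, whenever $10t \le k \le n$.

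\par\medskip\noindent\textbf{Keywords:} subspace designs; rank distance codes; polar spaces; regular systems.

\par\smallskip\noindent\textbf{Mathematics Subject Classification:} Primary 51E20; Secondary 05B05, 51A50.
\end{abstract}

\section{Introduction}

Let $q$ be a prime power and let $V$ be a vector space of dimension $v$ over $\GF(q)$. Write $[m] = (q^m-1)/(q-1)$. A {\em $t$--$(v,k,\lambda)_q$ design} is a set $\cB$ of $k$--subspaces of $V$, called {\em blocks}, such that every $t$--subspace of $V$ lies in exactly $\lambda$ blocks. Repeated blocks are not allowed. The design is {\em non--trivial} if $\cB$ is neither empty nor the set of all $k$--subspaces. These objects go back to Cameron \cite{Cam} and Delsarte \cite{D1}. The first non--trivial examples with $t=2$ are due to Thomas \cite{Th}. Further $2$--designs were given in \cite{Su2, It, BEOVW, BKKL}, and a $3$--design was found by computer in \cite{BKL}. To our knowledge, no explicit non--trivial design with $t \ge 4$ has been described; see the survey \cite{BKW}.

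For general $t$ the known results are probabilistic. Fazeli, Lovett and Vardy \cite{FLV} proved that a non--trivial design with at most $q^{12(t+1)v}$ blocks exists if $k > 12(t+1)$ and $v \ge ckt$, where $c$ is an absolute constant. They posed the problem of producing non--trivial designs with large $t$ efficiently. Keevash, Sah and Sawhney \cite{KSS} showed that, for fixed $q,t,k,\lambda$ and sufficiently large $v$, the divisibility conditions suffice for existence.

Designs in a finite classical polar space of rank $n$ are defined in the same way, by using totally isotropic subspaces. For $k=n$ they are also called {\em regular systems}. The two families of generators of a hyperbolic quadric are $(n-1)$--designs. The other explicit examples we are aware of have $t \le 2$, see \cite{BLL, KSW}. Wei{\ss} \cite{We} proved, again probabilistically, that non--trivial $t$--designs exist if $k > 21t/2$ and $n \ge ck^2$. This range does not include generators. For $k=n$, $t \ge 2$ and $\lambda = 1$, most parameters have been ruled out \cite{SW, St}.

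\bigskip

Our construction is related to the work of Cossidente, Marino and Pavese \cite{CMP} on symmetric and Hermitian rank distance codes. They view matrices as generators disjoint from a fixed generator, and in \cite[Section 6.2.2]{CMP} they build a large code by placing a spread in the residue of each point of a fixed plane. We use the same view of matrices, and our gluing for designs resembles theirs. We fix a subspace $W$ and, in the residue of each subspace of $W$ of dimension at most $t$, we place some cosets of a rank distance code. The numbers of cosets are determined by a triangular linear system. The main point is that this system has a positive integral solution which does not exceed the numbers of available cosets.

Two further ingredients are known. A lifted Gabidulin code covers uniformly the $t$--subspaces disjoint from $W$, see \cite{D2, ES}. The partition of the $k$--subspaces by their position with respect to a fixed subspace underlies the recursive constructions of \cite{BKKL}.

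\bigskip

In the projective case we show that, if
$$
v \ge 2k \quad \mbox{ and } \quad (k-2t)(v-k) \ge tk - \binom{t}{2},
$$
then there is an explicit non--trivial $t$--$(v,k,\lambda)_q$ design with
$$
\lambda = q^{t(v-k)}\,[k][k-1] \cdots [k-t+1]
$$
and fewer than $q^{t(2v-k)}$ blocks, see Theorem \ref{projective}. Its blocks can be listed deterministically, in polynomial time per block (Remark \ref{algorithm}), which solves the problem of \cite{FLV}. Together with duality, the theorem covers all $v,k$ with $3t \le k \le v-3t$ (Corollary \ref{range}). It thus improves the bounds of \cite{FLV} on $k$, on $v$ and on the number of blocks. In particular $v=6t$ suffices, whereas \cite{FLV} requires $v$ of order $t^2$, and $v \ge 2t+2$ is necessary. Unlike \cite{KSS}, we do not obtain small values of $\lambda$.

\bigskip

The last section deals with polar spaces. We construct non--trivial $t$--designs for every type of polar space, every field and all $k$ with $10t \le k \le n$ (Theorem \ref{polar} and Corollary \ref{generators}). For generators, $\lambda$ is a power of the characteristic and there are fewer than $q^{(4t+2)n}$ blocks.

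\section{Preliminaries}

\subsection{Projective and polar spaces}

All dimensions are vector space dimensions, and $1 \le t < k$ throughout. We put $[m]! = [1][2]\cdots[m]$ and denote by $\gs{m}{r}$ the number of $r$--subspaces of $\GF(q)^m$. We shall use the estimates $q^{m-1} \le [m] < q^m$ and $\gs{m}{r} \ge q^{r(m-r)}$, and the standard identities
\begin{equation}\label{identities}
\gs{m}{r}\gs{r}{s} = \gs{m}{s}\gs{m-s}{r-s}, \qquad \sum_{j=0}^{m} (-1)^j q^{\binom{j}{2}} \gs{m}{j} = 0 \quad (m \ge 1).
\end{equation}

The finite classical polar spaces of rank $n$ over $\GF(q)$, and their parameters $e$, are
$$
\begin{array}{c|cccccc}
 & \cQ^+(2n-1,q) & \cH(2n-1,q) & \cW(2n-1,q) & \cQ(2n,q) & \cH(2n,q) & \cQ^-(2n+1,q) \\ \hline
e & 0 & 1/2 & 1 & 1 & 3/2 & 2
\end{array}
$$
where $q$ is a square in the Hermitian cases. For $q$ even, $\cQ(2n,q)$ is isomorphic to $\cW(2n-1,q)$ and will be identified with it. By a subspace of a polar space we mean a totally isotropic subspace, or a totally singular one for a quadric. Those of dimension $n$ are the {\em generators}. Put
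$$
a_i = q^{n+e-1-i}, \qquad 0 \le i \le n-1.
$$
These are integers.

Let $\cP$ be $\PG(v-1,q)$ or a polar space of rank $n$, and let $N_r$ be the number of its $r$--subspaces. Then
\begin{equation}\label{numbers}
N_r = \gs{v}{r} \quad \mbox{ or } \quad N_r = \gs{n}{r} \prod_{i=0}^{r-1} (a_i+1),
\end{equation}
respectively, see \cite[Lemma 9.4.1]{BCN}. A $t$--design of $k$--subspaces of $\cP$ having $N$ blocks satisfies $\lambda = N \gs{k}{t}/N_t$.

\subsection{Rank distance codes}

Let $\cM$ be an additive group of $m \times m'$ matrices over $\GF(q)$. For a subspace $X$ of $\GF(q)^m$, put
$$
\cM_X = \{M \in \cM \;\; | \;\; x^\top M = 0 \mbox{ for all } x \in X\}.
$$
We call a subgroup $\cC$ of $\cM$ {\em $t$--complete} if $\cC + \cM_X = \cM$ whenever $\dim X \le t$.

Recall that, if $X$ is a $j$--dimensional $\GF(q)$--subspace of $\GF(q^{m'})$, then every $\GF(q)$--linear map $X \to \GF(q^{m'})$ can be written uniquely as
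\begin{equation}\label{linearized}
x \longmapsto c_0 x + c_1 x^q + \dots + c_{j-1} x^{q^{j-1}}, \qquad c_i \in \GF(q^{m'}).
\end{equation}
Indeed, a non--zero polynomial of this shape has fewer than $q^j$ roots, and there are as many polynomials as linear maps. The next lemma is due to Delsarte \cite{D2}, see also \cite{Ga}. We include the short proof.

\begin{lemma}\label{gabidulin}
Let $\cM$ be the space of all $m \times m'$ matrices and let $t \le \min\{m,m'\}$. A subspace $\cC$ of $\cM$ is $t$--complete if and only if every non--zero matrix of its dual $\cC^\perp$ has rank greater than $t$. There is a $t$--complete subspace of size $q^{t \max\{m,m'\}}$.
\end{lemma}
\begin{proof}
Duals are taken with respect to the product $\sum_{i,j} M_{ij}M'_{ij}$. The space $\cM_X^\perp$ consists of the matrices whose columns lie in $X$, and $(\cC+\cM_X)^\perp = \cC^\perp \cap \cM_X^\perp$. This gives the first assertion. It follows that transposition preserves $t$--completeness, so we may assume $m \le m'$. View $\cM$ as the space of linear maps from an $m$--subspace of $\GF(q^{m'})$ to $\GF(q^{m'})$. By \eqref{linearized}, the $q^{tm'}$ maps $x \mapsto \sum_{i<t} c_i x^{q^i}$ induce all linear maps on every $t$--subspace. Hence they form a $t$--complete subspace.
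\end{proof}

\begin{lemma}\label{restricted}
Let $\cM$ be the group of symmetric, Hermitian or alternating $m \times m$ matrices over $\GF(q)$, where $m \ge 2t$. Then $\cM$ has a $t$--complete subgroup of index at least $q^{m(m-4t-1)/2}$.
\end{lemma}
\begin{proof}
Let $M^*$ be the conjugate transpose of $M$ in the Hermitian case, and the transpose otherwise. Let $\cG$ be the $2t$--complete space of $m \times m$ matrices of size $q^{2tm}$ given by Lemma \ref{gabidulin}. For $\dim X \le t$, consider
$$
Z_X = \{M \;\; | \;\; x^\top M = x^\top M^* = 0 \mbox{ for all } x \in X\}.
$$
A matrix of $Z_X^\perp$ is a sum of two matrices of rank at most $t$. Hence $\cG^\perp \cap Z_X^\perp = 0$, that is, every $m \times m$ matrix belongs to $\cG + Z_X$.

Put $\theta(M) = M - M^*$ in the alternating case and $\theta(M) = M + M^*$ otherwise. Then $\theta$ is an additive map to $\cM$ and $\theta(Z_X) \subseteq \cM_X$. In the alternating and Hermitian cases $\theta$ is onto. So $\theta(\cG)$ is $t$--complete, and the bound follows from $|\cM| \ge q^{m(m-1)/2}$. In the symmetric case $\cM$ is generated by the image of $\theta$ and the diagonal matrices. So $\theta(\cG)$ and the diagonal matrices generate a $t$--complete subgroup. Its size is at most $q^{2tm+m}$, while $|\cM| = q^{m(m+1)/2}$.
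\end{proof}

\section{Subspaces meeting a fixed subspace}

Fix a subspace $W$ of $\cP$ of dimension $w \ge k$. If $\cP$ is a polar space, we require $W$ to be a generator. For a subspace $K$ of $\cP$, put $s(K) = \dim (K \cap W)$. The stabilizer of $W$ in the full linear group or isometry group is transitive on the $t$--subspaces $T$ with a given value of $s(T)$. For polar spaces this follows from Witt's theorem, since $T \cap W^\perp = T \cap W$.

Let $\cX_s$ be the set of $k$--subspaces $K$ of $\cP$ with $s(K) = s$. A given $r$--subspace of $W$ lies in a proportion $\gs{k}{r}/N_r$ of all $k$--subspaces. Hence the average of $\gs{s(K)}{r}$ over all $k$--subspaces $K$ equals
$$
\mu_r = \frac{\gs{w}{r}\gs{k}{r}}{N_r}.
$$
We want to reproduce $\mu_0, \dots, \mu_t$ by using only $\cX_0, \dots, \cX_t$. To this end define
\begin{equation}\label{ps}
p_s = \sum_{r=s}^{t} (-1)^{r-s} q^{\binom{r-s}{2}} \gs{r}{s} \mu_r, \qquad 0 \le s \le t.
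\end{equation}

\begin{lemma}\label{weights}
For $0 \le r \le t$ we have $\sum_{s=0}^t p_s \gs{s}{r} = \mu_r$. In particular $\sum_{s} p_s = 1$. Moreover, if
\begin{equation}\label{decay}
[r+1]\,\mu_{r+1} < \mu_r \qquad \mbox{for } 0 \le r < t,
\end{equation}
then $0 < p_s \le \mu_s$ for $0 \le s \le t$.
\end{lemma}
\begin{proof}
For $r \le u \le t$, the coefficient of $\mu_u$ in $\sum_s p_s \gs{s}{r}$ is
$$
\gs{u}{r} \sum_{s=r}^{u} (-1)^{u-s} q^{\binom{u-s}{2}} \gs{u-r}{u-s}.
$$
By \eqref{identities} it equals $1$ if $u=r$ and $0$ otherwise. In \eqref{ps}, the ratio between the absolute values of the terms of indices $r+1$ and $r$ is
$$
\frac{q^{r-s}}{[r-s+1]} \cdot \frac{[r+1]\,\mu_{r+1}}{\mu_r},
$$
which is less than $1$ if \eqref{decay} holds. Thus \eqref{ps} is an alternating sum with strictly decreasing terms, the first of which is $\mu_s$.
\end{proof}

A partition of a set of $k$--subspaces is said to be {\em $t$--balanced} if, for every $t$--subspace $T$, all classes have the same number of members through $T$. This number may depend on $T$. By double counting, the classes of such a partition have equal size.

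\begin{lemma}\label{gluing}
For $0 \le s \le t$, let $\cB_s$ be a union of classes of a $t$--balanced partition of $\cX_s$. If $|\cB_s| = N p_s$, with $N>0$ independent of $s$, then $\cB = \cB_0 \cup \dots \cup \cB_t$ is a non--trivial $t$--design of $\cP$ with $N$ blocks.
\end{lemma}
\begin{proof}
For $K \in \cX_s$, put $\omega(K) = p_s/|\cX_s|$ if $s \le t$ and $\omega(K) = 0$ otherwise. Since the partitions are $t$--balanced, $\cB_s$ contains a proportion $|\cB_s|/|\cX_s|$ of the members of $\cX_s$ through a $t$--subspace $T$. Hence $T$ lies in $N \sum_{K \supseteq T} \omega(K)$ blocks, and it is enough to show that
$$
g(T) = \sum_{K \supseteq T} \left( \omega(K) - \frac{1}{N_k} \right)
$$
vanishes. By transitivity, $g(T)$ depends only on $s(T)$. Let $0 \le r \le t$ and count the chains $S \subseteq T \subseteq K$, where $S$ is an $r$--subspace of $W$. By Lemma \ref{weights},
$$
\sum_T g(T) \gs{s(T)}{r} = \gs{k-r}{t-r} \sum_K \left( \omega(K) - \frac{1}{N_k} \right) \gs{s(K)}{r} = \gs{k-r}{t-r} (\mu_r - \mu_r) = 0.
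$$
Taking $r = t, t-1, \dots, 0$ in turn, we find that $g(T) = 0$ whenever $s(T) = r$. Therefore $\cB$ is a $t$--design. It is non--trivial because no $k$--subspace of $W$ is a block.
\end{proof}

\section{Matrices and designs in projective spaces}

Let $\cP = \PG(v-1,q)$, where $v \ge 2k$ and $k > 2t$. Write $V = W \oplus W'$, with $\dim W = w = v-k$ and $\dim W' = k$, and let $\pi$ be the projection onto $W'$.

Let $0 \le s \le t$. For an $s$--subspace $A$ of $W$, a $(k-s)$--subspace $U$ of $W'$ and a linear map $f : U \to W/A$, put
$$
L(A,U,f) = \{u + x \;\; | \;\; u \in U, \; x \in W, \; x + A = f(u)\}.
$$
Every $K \in \cX_s$ arises in this way from exactly one triple, in which $A = K \cap W$ and $U = \pi(K)$.

For each pair $(A,U)$, identify $W/A$ with $\GF(q^{w-s})$, and identify $U$ with a subspace of this field. This is possible since $k \le w$. By \eqref{linearized}, $f$ has a unique expression
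$$
f(x) = c_0 x + c_1 x^q + \dots + c_{k-s-1} x^{q^{k-s-1}}.
$$
The tuple $(c_t, \dots, c_{k-s-1})$ has $(k-s-t)(w-s)$ coordinates over $\GF(q)$. After numbering the elements of $\GF(q)$ from $0$ to $q-1$, we read these coordinates as the base $q$ digits of an integer. We call this integer the {\em label} of $L(A,U,f)$.

\begin{lemma}\label{labels}
The labels define a $t$--balanced partition of $\cX_s$ into $q^{(k-s-t)(w-s)}$ classes, each of size $\gs{w}{s}\gs{k}{s} q^{t(w-s)}$.
\end{lemma}
\begin{proof}
There are $\gs{w}{s}\gs{k}{s}$ pairs $(A,U)$. Fix one of them and let $\cM$ be the space of linear maps $U \to W/A$. The maps with a given label form a coset of the $t$--complete subspace $\cC$ described in the proof of Lemma \ref{gabidulin}, and $|\cC| = q^{t(w-s)}$. Suppose that a $t$--subspace $T$ lies in some $L(A,U,f_0)$, and put $X = \pi(T) \subseteq U$. Then $T \subseteq L(A,U,f)$ if and only if $f \in f_0 + \cM_X$. Since $\cC + \cM_X = \cM$, every coset of $\cC$ contains exactly $|\cC \cap \cM_X|$ such maps. Summing over the pairs $(A,U)$ gives the result.
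\end{proof}

For $0 \le s \le t$, define the integer
\begin{equation}\label{hs}
h_s = q^{ts}\,[s]! \sum_{r=s}^{t} (-1)^{r-s} q^{\binom{r-s}{2}} \gs{w-s}{r-s} \prod_{i=s}^{r-1} [k-i] \prod_{i=r}^{t-1} [v-i].
\end{equation}
Furthermore, put
$$
N = q^{tw} \prod_{i=0}^{t-1} [v-i], \qquad \Delta = (k-2t)(v-k) - tk + \binom{t}{2}.
$$

\begin{lemma}\label{room}
For $0 \le s \le t$ we have
$$
h_s \gs{w}{s}\gs{k}{s} q^{t(w-s)} = N p_s \qquad \mbox{ and } \qquad 0 < q^{\Delta} h_s \le q^{(k-s-t)(w-s)}.
$$
\end{lemma}
\begin{proof}
By \eqref{identities} and \eqref{numbers}, for $s \le r \le t$,
$$
\gs{r}{s} \mu_r = \gs{w}{s} \gs{w-s}{r-s} \prod_{i=0}^{r-1} \frac{[k-i]}{[v-i]}.
$$
Since $\prod_{i<s} [k-i] = \gs{k}{s}[s]!$, the equality follows by comparing \eqref{ps} with \eqref{hs}.

For positive integers $a,b$ we have $[a][b] < [a+b]$. Hence
$$
\frac{[r+1]\,\mu_{r+1}}{\mu_r} = \frac{[w-r][k-r]}{[v-r]} < 1,
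$$
and Lemma \ref{weights} yields $0 < p_s \le \mu_s$. Therefore $h_s > 0$ and
$$
h_s\, q^{t(w-s)} \le \frac{N}{\gs{v}{s}} \le q^{tw + tv - \binom{t}{2} - s(v-s)}.
$$
As $v = k+w$, we have $tw + tv - \binom{t}{2} = kw - \Delta$ and $kw - s(v-s) = (k-s)(w-s)$. So the last exponent equals $(k-s)(w-s) - \Delta$, as required.
\end{proof}

\begin{cons}\label{cons1}
Assume that $\Delta \ge 0$. For $0 \le j < q^\Delta$, let $\cB^{(j)}$ be the set of $k$--subspaces $K$ of $V$ such that $s = \dim(K \cap W)$ is at most $t$ and the label $\ell$ of $K$ satisfies
$$
j h_s \le \ell < (j+1) h_s.
$$
\end{cons}

\begin{theorem}\label{projective}
Let $q$ be a prime power, let $k > 2t$ and $v \ge 2k$, and suppose that $\Delta = (k-2t)(v-k) - tk + \binom{t}{2} \ge 0$. Then the sets $\cB^{(j)}$ are $q^\Delta$ pairwise disjoint non--trivial $t$--$(v,k,\lambda)_q$ designs, where
$$
\lambda = q^{t(v-k)} \prod_{i=0}^{t-1} [k-i].
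$$
Each of them has $q^{t(v-k)} \prod_{i=0}^{t-1} [v-i] < q^{t(2v-k)}$ blocks.
\end{theorem}
\begin{proof}
By Lemmas \ref{labels} and \ref{room}, every non--negative integer less than $q^\Delta h_s$ occurs as a label in $\cX_s$. Thus $\cB^{(j)} \cap \cX_s$ is a union of $h_s$ classes of a $t$--balanced partition and has size $Np_s$. By Lemma \ref{gluing}, $\cB^{(j)}$ is a non--trivial $t$--design with $N$ blocks, and $\lambda = N\gs{k}{t}/\gs{v}{t}$ has the stated value. Different values of $j$ use different labels.
\end{proof}

\begin{cor}\label{range}
For every prime power $q$ there is an explicit non--trivial $t$--$(v,k,\lambda)_q$ design, for some $\lambda$, in each of the following cases:
\begin{itemize}
\item $3t \le k \le v-3t$;
\item $k > 2t$ and $v - k \ge \max\{k, 3t(t+1)/2\}$.
\end{itemize}
The least $v$ for which a non--trivial $t$--design over $\GF(q)$ exists satisfies $2t+2 \le v \le 6t$.
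\end{cor}
\begin{proof}
If $3t \le k \le v/2$, then $(k-2t)(v-k) \ge tk$, so $\Delta \ge 0$. In the second case,
$$
\Delta = (k-2t-1)(v-k-t) + \left( v-k-\frac{3t(t+1)}{2} \right) \ge 0.
$$

For $k > v/2$ we use the duality of designs \cite{Su1}, whose proof we recall. Let $\cB$ be a $t$--design with blocks of dimension $k'$, and let $S$ be a subspace of codimension $c \le t$. For $r \le c$, the set $\cB$ is an $r$--design, so $\sum_{K \in \cB} \gs{\dim (K \cap S)}{r}$ does not depend on $S$. Now $d = \dim(K \cap S)$ lies between $k'-c$ and $k'$, and $\gs{d}{r}$ is a polynomial of degree $r$ in $q^d$. Hence these $c+1$ sums determine the number of blocks with each value of $d$. In particular, the number of blocks contained in $S$ does not depend on $S$.

Taking $c=t$ and $k' = v-k$, we see that the annihilators of the blocks form a $t$--design of $k$--subspaces of the dual space. This completes the first case, and $k=3t$, $v=6t$ gives the upper bound. If $v-k' \le t$, taking $c = v-k'$ shows that $\cB$ is trivial. A design with $k'=t$ is trivial as well. So a non--trivial design has $t < k' < v-t$, whence $v \ge 2t+2$.
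\end{proof}

For instance, for every $q$ we obtain $q^6$ pairwise disjoint $4$--$(24,12,\lambda)_q$ designs with $\lambda = q^{48}[12][11][10][9]$, and a $5$--$(29,14,\lambda)_q$ design with $\lambda = q^{75}[14][13][12][11][10]$.

\begin{remark}\label{algorithm}
The identifications used to define the labels can be fixed by means of reduced echelon bases and one irreducible polynomial of each degree $w-t, \dots, w$. The integers $h_s$ are given by \eqref{hs} and have $O(v^2)$ digits in base $q$. Once the polynomials are fixed, deciding whether a subspace is a block takes time polynomial in $v$ and $\log q$: one finds $A$, $U$ and the coefficients of $f$ by linear algebra, and then compares integers. By running through $A$, $U$, the permitted labels and $c_0, \dots, c_{t-1}$, one lists the design in polynomial time per block. This remains true if the polynomials are found by exhaustive search, since there are more than $q^w$ blocks.
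\end{remark}

\begin{prob}
Our construction splits $\cX_t$ by using $(k-t) \times (w-t)$ matrices, and therefore needs $k > 2t$. Find explicit non--trivial $t$--$(v,t+1,\lambda)_q$ designs for all $t$.
\end{prob}

\section{Restricted matrices and designs in polar spaces}

Let $\cP$ be a polar space of rank $n$ with underlying vector space $V$, let $W$ be a generator, and assume that $10t \le k \le n$.

\begin{lemma}\label{strata}
$|\cX_s| = \gs{n}{k}\gs{k}{s}\, a_s a_{s+1} \cdots a_{k-1}$.
\end{lemma}
\begin{proof}
By \eqref{numbers}, a polar space of rank $m$ has $[m]q^{m+e-1}$ points off a generator $\Pi$. If $P$ is one of them, a subspace $K$ through $P$ meets $\Pi$ trivially if and only if $K/P$ meets trivially the generator $((\Pi \cap P^\perp)+P)/P$ of the residue $P^\perp/P$. By counting complete flags, we find that $\gs{m}{j} \prod_{i<j} q^{m+e-1-i}$ subspaces of dimension $j$ meet $\Pi$ trivially. Apply this in the residue of each $s$--subspace of $W$, with $m = n-s$ and $j = k-s$, and use \eqref{identities}.
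\end{proof}

Let $\beta$ be the sesquilinear form of $\cP$, or the polar form if $\cP$ is a quadric. In the Hermitian case we scale $\beta$ so that it is skew--Hermitian. Choose a generator $W'$ disjoint from $W$. Then $V = W^\perp \oplus W'$, and we denote by $\pi$ the projection onto $W'$.

Let $\cM$ be the group of symmetric, Hermitian or alternating forms on $W'$, according as $\cP$ is symplectic, Hermitian or orthogonal. For $f \in \cM$, define the linear map $\varphi_f : W' \to W$ by $\beta(\varphi_f(x), y) = f(x,y)$ for $x,y \in W'$, and put
$$
\tau_f : x \in V \longmapsto x + \varphi_f(\pi(x)) \in V.
$$
By the choice of $\cM$, the map $\tau_f$ is an isometry. It fixes $W$ pointwise, and $\tau_f \tau_{f'} = \tau_{f+f'}$. Hence $\cM$ acts on each $\cX_s$. When $V = W \oplus W'$, the map $f \mapsto \tau_f(W')$ is the correspondence between matrices and generators used in \cite[Lemmas 3.1 and 4.1]{CMP}. Put
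$$
R = \begin{cases}
q^{t(n+2)} & \mbox{ if } k < n, \\
q^{(n-t)(n-5t-1)/2} & \mbox{ if } k = n.
\end{cases}
$$

\begin{lemma}\label{split}
We have $R \ge q^{t(n+2)}$, and for $0 \le s \le t$ the set $\cX_s$ has a $t$--balanced partition into $R$ classes.
\end{lemma}
\begin{proof}
It suffices to partition each $\cM$--orbit on $\cX_s$. Along an orbit, the subspaces $A = K \cap W$ and $U = \pi(K)$ do not depend on $K$. Since $K \cap W^\perp = A$, we have $m := \dim U = k-s \ge 9t$. Moreover $U$ lies in $A^\perp \cap W'$, which has dimension $n-s$. Write $A^\perp \cap W' = U \oplus U'$, where $m' := \dim U' = n-k$. If $\tau_f$ stabilizes $K$, then $\varphi_f(U) \subseteq A$, and hence $f$ vanishes on $U \times (U \oplus U')$.

Put $Y = U'$ if $m' \ge 3t$, and $Y = U$ otherwise. Let $\cM'$ be the group of restrictions of the forms of $\cM$ to $U \times Y$. If $Y=U'$, it consists of all $m \times m'$ matrices. If $Y=U$, it consists of all symmetric, Hermitian or alternating $m \times m$ matrices. Let $\cC'$ be the $t$--complete subgroup of $\cM'$ given by Lemma \ref{gabidulin} or Lemma \ref{restricted}, respectively, and let $\cC$ be its preimage in $\cM$. As $\cC$ contains the stabilizer of $K$, the $\cM$--orbit splits into $|\cM : \cC| = |\cM' : \cC'|$ orbits of $\cC$.

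We claim that this partition is $t$--balanced. Let $T$ be a $t$--subspace of a member of the orbit, and put $X = \pi(T) \subseteq U$. Take a basis of $W'$ containing bases of $U$ and $U'$. A form of $\cM'_X$ extends to a form of $\cM_X$: give the value zero to all entries not prescribed by the form or by symmetry. Hence $\cC + \cM_X = \cM$. It follows that $\cM_X$ permutes the $\cC$--orbits transitively. Since $\cM_X$ fixes $T$ pointwise, the claim is proved.

Both $|\cM : \cC|$ and $R$ are powers of the characteristic. So the classes can be merged into $R$ classes of a $t$--balanced partition, provided that $|\cM : \cC| \ge R$. Note that $n \le m + m' + t$. If $m' \ge 3t$, then $k<n$ and
$$
\log_q |\cM : \cC| = mm' - t\max\{m,m'\} \ge \tfrac{2}{3} mm',
$$
whereas
$$
t(n+2) \le tm + tm' + 3t^2 \le \left( \tfrac13 + \tfrac19 + \tfrac19 \right) mm'.
$$
If $m' < 3t$, then $n+2 \le m+4t+1$ and
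$$
\log_q |\cM : \cC| \ge \frac{m(m-4t-1)}{2} \ge 2tm \ge t(n+2).
$$
For $k=n$, the expression $m(m-4t-1)/2$ is smallest at $s=t$, where it equals $\log_q R$. This proves both assertions.
\end{proof}

Assume now that $(k,e) \ne (n,0)$. Put $D = \prod_{i=0}^{t-1}(a_i+1)$ and, for $0 \le s \le t$, define the integer
$$
\bar h_s = a_0 \cdots a_{s-1} \sum_{r=s}^{t} (-1)^{r-s} q^{\binom{r-s}{2}} \gs{k-s}{r-s} \prod_{i=r}^{t-1} (a_i+1).
$$

\begin{lemma}\label{room2}
For $0 \le s \le t$ we have $\bar h_s \gs{k}{s} = a_0 \cdots a_{s-1} D\, p_s$ and $0 < \bar h_s \le R$.
\end{lemma}
\begin{proof}
By \eqref{numbers}, $\mu_r = \gs{k}{r}/\prod_{i<r}(a_i+1)$. The equality follows from \eqref{ps} and \eqref{identities}. Next,
$$
\frac{[r+1]\,\mu_{r+1}}{\mu_r} = \frac{[k-r]}{a_r+1} < \frac{q^{1-(n+e-k)}}{q-1} \le 1,
$$
because either $n+e-k \ge 1$, or $n+e-k = 1/2$ and $q \ge 4$. By Lemma \ref{weights}, $0 < p_s \le \mu_s$, and hence $0 < \bar h_s \le D$. Finally $a_i + 1 \le q^{n+2}$, so $D \le R$ by Lemma \ref{split}.
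\end{proof}

\begin{cons}\label{cons2}
For each $s$ with $0 \le s \le t$, take $\bar h_s$ of the $R$ classes of the partition of $\cX_s$ given by Lemma \ref{split}. Let $\bar\cB$ be the union of all these classes.
\end{cons}

\begin{theorem}\label{polar}
Let $\cP$ be a finite classical polar space of rank $n$ and parameter $e$ over $\GF(q)$. Let $10t \le k \le n$ and $(k,e) \ne (n,0)$. Then $\bar\cB$ is a non--trivial $t$--design of $k$--subspaces of $\cP$, with
$$
\lambda = \frac{1}{R} \gs{n-t}{k-t}\, q^{k(n+e-1) - \binom{k}{2}}.
$$
\end{theorem}
\begin{proof}
By Lemmas \ref{strata} and \ref{room2},
$$
|\bar\cB \cap \cX_s| = \frac{\bar h_s |\cX_s|}{R} = \bar N p_s, \qquad \mbox{where } \bar N = \frac{D}{R} \gs{n}{k} a_0 \cdots a_{k-1}.
$$
By Lemma \ref{gluing}, $\bar\cB$ is a non--trivial $t$--design with $\bar N$ blocks. Since $N_t = \gs{n}{t} D$, we get $\lambda = \bar N \gs{k}{t}/N_t = \gs{n-t}{k-t} a_0 \cdots a_{k-1}/R$.
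\end{proof}

In the excluded case $(k,e) = (n,0)$, either family of generators of $\cQ^+(2n-1,q)$ is already a non--trivial $t$--design. For the other polar spaces, taking $k=n$ gives a design with $D\lambda \le q^{t(n+2)}\lambda$ blocks, and we obtain the following.

\begin{cor}\label{generators}
Every finite classical polar space of rank $n \ge 10t$ over $\GF(q)$, other than a hyperbolic quadric, has an explicit non--trivial $t$--design of generators with
$$
\lambda = q^{n(3t+e) - t(5t+1)/2}
$$
and fewer than $q^{(4t+2)n}$ blocks.
\end{cor}

\end{document}
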